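\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\bar{\mathbb{Q}}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
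\newcommand{\one}{\mathbf{1}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Sup-norms of newforms on quaternion division algebras over $\F_q(T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A newform of squarefree level $N$ on a quaternion division algebra over $\F_q(T)$ is shown to have sup-norm at most $\sqrt q\,|N|^{\theta_q}$ times its $L^2$-norm, with an explicit exponent $\theta_q=O(1/\log q)$. This gives the expected bound $|N|^{\varepsilon}$ in the compact case of the sup-norm problem, once $q$ is large in terms of $\varepsilon$. It also gives explicit Ramanujan graphs with an almost flat orthonormal basis of eigenvectors.
\end{abstract}

\maketitle

\section{Introduction}

Let $C=\PP^1$ over the finite field $\F_q$, with function field $F=\F_q(T)$ and adele ring $\A_F$. Let $B$ be a quaternion division algebra over $F$. Let $\cR$ be an Eichler order of squarefree level in $B$, viewed as a sheaf of $\cO_C$-algebras. Its reduced discriminant is a squarefree divisor $N$. Thus $\cR_v$ is a full matrix ring if $v\nmid N$, the maximal order if $B$ is ramified at $v$, and an Iwahori order at the other places of $N$. Write $n=\deg N$ and $|N|=q^n$. The set
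\begin{equation}\label{X}
X=B^*\backslash (B\otimes\A_F)^*/\A_F^*\prod_v\cR_v^*
\end{equation}
is finite, with $|N|^{1+o(1)}$ elements. We give it the probability measure induced by Haar measure.

\begin{definition}
A function $\varphi:X\to\C$ is called a newform of level $N$ if it generates an irreducible infinite dimensional automorphic representation whose Jacquet--Langlands transfer to ${\rm PGL}_2$ has conductor $N$.
\end{definition}

The sup-norm problem in the level aspect asks for the smallest exponent $\theta$ such that
\begin{equation}\label{sup}
\|\varphi\|_\infty\ll|N|^{\theta+\varepsilon}\|\varphi\|_2 .
\end{equation}
The trivial exponent is $1/2$. For squarefree level, the expected exponent is $0$.

Over $\mathbb Q$, the trivial exponent was first improved by Blomer--Holowinsky \cite{BH} for the matrix algebra, and by Templier \cite{Te} for indefinite division algebras. The exponent $1/3$ is due to Harcos--Templier \cite{HT} for the matrix algebra and to Blomer--Michel \cite{BM} for definite algebras. Khayutin--Nelson--Steiner \cite{KNS} obtained $1/4$ for all quaternion algebras. Over $\F_q(T)$, Sawin \cite{Sa1} treated the matrix algebra by $\ell$-adic methods, with an exponent which tends to $1/4$ as $q$ grows. His proof uses the Whittaker expansion, which does not exist for a division algebra. He suggested that a geometric method should apply in such cases too, if suitable Hecke eigensheaves can be constructed.

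We treat all quaternion division algebras over $\F_q(T)$, with an exponent which tends to $0$.

\begin{theorem}\label{thm}
Let $B$ be a quaternion division algebra over $\F_q(T)$, and let $\varphi$ be a newform on $B$ of squarefree level $N$. Then
\[
\|\varphi\|_\infty\le\sqrt q\;C_q^{\deg N}\,\|\varphi\|_2,\qquad\text{where}\quad C_q=\frac{2}{(1-q^{-1/2})^3}.
\]
\end{theorem}

Thus (\ref{sup}) holds with $\theta=\theta_q:=\log C_q/\log q$. The bound is uniform in $B$, and there is no condition on the characteristic. Since $C_q\le3$ for $q\ge64$, we obtain the expected estimate over large fields.

\begin{cor}\label{cor1}
Let $\varepsilon>0$ and $q\ge\max(64,3^{1/\varepsilon})$. Every newform $\varphi$ of squarefree level $N$ on a quaternion division algebra over $\F_q(T)$ satisfies
\[
\|\varphi\|_2\le\|\varphi\|_\infty\le\sqrt q\,|N|^{\varepsilon}\|\varphi\|_2 .
\]
\end{cor}

The proof of Theorem \ref{thm} has three parts. In Section 2, we show that the cohomology of an additive twist of Hecke eigenvalues lies in two consecutive degrees. In Section 3, we use the fact that $B$ splits over a finite extension of the constant field. Over that extension, the additive twists are the stalks of the Hecke eigensheaf of Drinfeld \cite{Dr1,Dr2} and Heinloth \cite{He}, and we descend this sheaf to $\F_q$. Its trace function is then small at every point. The remaining difficulty is that its $L^2$-norm could also be small, or even zero, and no Whittaker expansion is available to compute it. In Section 4, we let the constant field $\F_{q^k}$ vary. The square of the norm becomes an exponential polynomial in $k$, and we show that it divides an explicit Rankin--Selberg residue. Unique factorization, as in Ritt's theory \cite{Ri}, then bounds it from below at $k=1$.

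Here is an application to graphs. Let $\mathfrak p\in\F_q[T]$ be irreducible of even degree $d\ge4$, and let $B$ be ramified exactly at $\mathfrak p$ and $\infty$. A maximal $\F_q[T]$-order of $B$ has $h=(q^d-1)/(q^2-1)$ right ideal classes. Its Brandt matrix at the prime $T$ is the adjacency matrix of a $(q+1)$-regular Ramanujan multigraph $\Gamma_{\mathfrak p}$ on $h$ vertices.

\begin{cor}\label{cor2}
The graph $\Gamma_{\mathfrak p}$ has an orthonormal basis of eigenvectors whose entries all have absolute value at most $\sqrt q\,C_q^3\,h^{-1/2+\theta_q}$.
\end{cor}

Every unit vector has an entry of absolute value at least $h^{-1/2}$, so these eigenvectors are nearly as flat as possible when $q$ is large.

\begin{remark}
One has $\theta_q<1/2$ for $q\ge23$, and $\theta_q<1/4$ for $q\ge73$. For $q\le19$, Theorem \ref{thm} is weaker than the trivial bound. We do not prove (\ref{sup}) with $\theta=0$ for any fixed $q$.
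\end{remark}

\section{Additive twists of Hecke eigenvalues}

We first fix notation. Choose a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\C$. Let $U=C\setminus N$, and let $S$ be the set of the $n$ geometric points of $N$. Let $\psi$ be a non-trivial additive character of $\F_q$, let $\psi_k$ be its lift to $\F_{q^k}$, and let $\cL_\psi$ be the Artin--Schreier sheaf.

We use the Jacquet--Langlands correspondence with strong multiplicity one \cite{JL,BR}, and the Langlands correspondence with its local compatibility \cite{Laf}. The transfer of $\varphi$ is an unramified twist of the Steinberg representation at each place of $N$. It corresponds to a middle extension sheaf $\cF$ on $C$ of rank $2$, lisse on $U$, pure of weight $0$, with trivial determinant on $U$ and with non-trivial unipotent local monodromy at each point of $S$. Unipotence shows that $\cF$ is not geometrically a sum of two characters, so it is geometrically irreducible. Its cohomology on $C$ is concentrated in degree $1$ and has dimension $n-4$. In particular, $n\ge4$.

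Let $V_m=H^0(C,\cO(m))$. Its projective space $P_m$ of lines parametrizes the effective divisors of degree $m$. Let $\cF^{(m)}$ be the sheaf of $S_m$-invariants in the direct image of $\cF^{\boxtimes m}$ under $C^m\to P_m$. Its trace function over $\F_{q^k}$ is denoted by $\lambda_k(D)$. These numbers are the coefficients of the $L$-function of $\cF$ over $\F_{q^k}$, and they are real.

Let $\cG$ be the pullback of $\cF^{(m)}$ to $V_m\setminus\{0\}$, extended by zero to $V_m$. Let $\cP_m$ be its Fourier transform on the dual space $V_m^\vee$, normalized so that the stalk at $e$ is
\[
R\Gamma_c\big(V_m\otimes\bar\F_q,\ \cG\otimes\cL_\psi(e)\big)[m+1]\big(\tfrac{m+1}2\big).
\]
The trace function of $\cP_m$ over $\F_{q^k}$ is the additive twist
\begin{equation}\label{twist}
e\longmapsto(-1)^{m+1}q^{-k(m+1)/2}\sum_{0\ne f\in V_m(\F_{q^k})}\lambda_k(\dv f)\,\psi_k(e(f)).
\end{equation}

\begin{theorem}\label{stalk}
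Let $m\ge n$. The complex $\cP_m$ is pure of weight $0$, and $\cP_m[m+1]$ is a geometrically irreducible perverse sheaf with full support. Every stalk of $\cP_m$ lies in degrees $0$ and $1$, with
\[
\dim H^0\le2^{n-3},\qquad \dim H^1\le3\cdot2^{n-3}.
\]
\end{theorem}

The singular locus which appears in the proof is the one found by Sawin \cite{Sa1}, who bounded the stalks by polar multiplicities. We gain more by finding the sheaf $\cF$ again along this locus, so that cancellation occurs a second time. For a related use of Artin's affine vanishing theorem, see \cite{Sa2}.

For the rest of this section, we work over $\bar\F_q$. Let $\one_b$ be the constant sheaf on $U^{(b)}\subset P_b$, extended by zero. Put $\cE=\Ql\oplus\one_1$. If $\sigma_{a,b}:P_a\times P_b\to P_m$ denotes addition of divisors, then
\begin{equation}\label{E}
\cE^{(m)}=\bigoplus_{a+b=m}(\sigma_{a,b})_*(\Ql\boxtimes\one_b).
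\end{equation}

\begin{lemma}\label{local}
On the strict henselization of $P_m$ at any point, $\cF^{(m)}$ has a finite filtration whose associated graded sheaf is $\cE^{(m)}$.
\end{lemma}

\begin{proof}
At a point of $U$, both $\cF$ and $\cE$ become constant of rank $2$. At a point of $S$, unipotence gives a local exact sequence $0\to\Ql\to\cF\to\one_1\to0$. The tensor product filtration on $\cF^{\boxtimes m}$ is $S_m$-stable, and taking invariants is exact.
\end{proof}

\begin{lemma}\label{vanish}
For $e\ne0$, we have $H^i_c(V_m,\cG\otimes\cL_\psi(e))=0$ for all $i>m+2$.
\end{lemma}

\begin{proof}
Let $j$ be the inclusion of $V_m$ in its projective completion, whose boundary is $P_m$. Let $\cC$ be the restriction of $Rj_*(\cG\otimes\cL_\psi(e))$ to $P_m$. There is an exact sequence
\[
H^{i-1}(P_m,\cC)\longrightarrow H^i_c(V_m,\cG\otimes\cL_\psi(e))\longrightarrow H^i(V_m,\cG\otimes\cL_\psi(e)).
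\]
The last group is zero for $i>m+1$ by Artin's theorem. It is enough to prove that
\begin{equation}\label{goal}
H^i(P_m,\cC)=0\qquad\text{for }i>m+1 .
\end{equation}

Near the boundary, write a point of $V_m$ as $f/w$, where $f$ lies in an affine hyperplane of $V_m$ not containing $0$. Such a hyperplane is a chart of $P_m$. The boundary is $w=0$, and the sheaf is $\cF^{(m)}\otimes\cL_\psi(e(f)/w)$. We use the following fact, which follows from \cite[1.3.1.2]{Lau} and the K\"unneth formula.

\smallskip
$(*)$ \emph{If $y$ is a coordinate on $\A^1$, then the external product of any sheaf with $\cL_\psi(y/w)$, or with $\cL_\psi(1/w)$, has direct image zero along $w=0$.}
\smallskip

Say that an effective divisor $c$ of degree at most $m$ annihilates $e$ if $e$ vanishes on the space $V_m(-c)$ of sections divisible by $c$. If $\deg{\rm lcm}(c,c')\le m$, then
\[
V_m(-c)+V_m(-c')=V_m(-\gcd(c,c')).
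\]
Hence two distinct minimal annihilators have a least common multiple of degree greater than $m$. In particular, each annihilator $D\in P_m$ dominates exactly one minimal annihilator $c$. Since $e\ne0$, we have $c\ne0$. Let $c_S$ be the sum of the points of $S$ in the support of $c$.

\smallskip
\emph{Step 1: the support of $\cC$.} Suppose that $\cC_D\ne0$. By Lemma \ref{local}, equation (\ref{E}) and proper base change, there is a point $(D_1,D_2)\in P_a\times P_b$ with $D_1+D_2=D$ at which the direct image of
\[
\one_b(f_2)\otimes\cL_\psi(e(f_1f_2)/w)
\]
is non-zero. By $(*)$, the function $e(f_1f_2)$ vanishes at this point, so $D$ annihilates $e$. Let $c\le D$ be the minimal annihilator.

If $D_2$ does not annihilate $e$, then $e(f_1f_2)$ has non-zero differential in $f_1$. We can take it as a coordinate $y$, and $(*)$ gives a contradiction. Thus $D_2\ge c$.

Let $S_2$ be the sum of the points of $S$ in the support of $D_2$. Near $D_2$, the sheaf $\one_b$ depends only on the coordinates $f_2(s)$ with $s\in S_2$. If $D_1+S_2$ does not annihilate $e$, then the differential of $e(f_1f_2)$ in $f_2$ is independent of the differentials of these coordinates, and $(*)$ applies again. Thus $D_1+S_2\ge c$. Adding the two inequalities at the points of $c$ gives $D\ge2c-c_S$.

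It follows that $\cC$ is supported on the union of the linear subspaces
\[
\Sigma_c=\{D\in P_m:\ D\ge2c-c_S\},
\]
where $c$ runs over the minimal annihilators. These subspaces are pairwise disjoint. Only finitely many are non-empty. Indeed, if $\Sigma_c$ and $\Sigma_{c'}$ are non-empty and $c_S=c'_S$, then
\[
\deg{\rm lcm}(c,c')\le\deg c+\deg c'-\deg c_S\le m,
\]
which forces $c=c'$.

\smallskip
\emph{Step 2: the restriction of $\cC$ to $\Sigma_c$.} Let $Z$ be the support of $c$, and let $U'=C\setminus Z$. Then $\Sigma_c$ is a finite disjoint union of strata $D'+U'^{(r)}$, where $D'$ is supported on $Z$ and has degree $m-r$. We claim that on such a stratum, $\cC$ is an iterated extension of complexes $\cF^{(r)}[-i]$ with $i\le m-r+1$.

The addition map $P_{m-r}\times U'^{(r)}\to P_m$ is \'etale along $\{D'\}\times U'^{(r)}$. Near this subvariety, it pulls $\cF^{(m)}$ back to $\cF^{(m-r)}\boxtimes\cF^{(r)}$. We represent the points of $U'^{(r)}$ by the sections $g\in V_r$ taking the value $1$ at a fixed point of $Z$. Apply Lemma \ref{local} at $D'$, to the first factor only. This reduces the claim to the direct image of
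\begin{equation}\label{model}
\one_b(f_2)\otimes\cF^{(r)}(g)\otimes\cL_\psi(e(f_1f_2g)/w)
\end{equation}
along $\{(D_1,D_2)\}\times U'^{(r)}$, where $D_1+D_2=D'$.

If $D_2\not\ge c$, then $D_2+\dv g$ never annihilates $e$. As in Step 1, the direct image vanishes along the whole stratum.

Suppose that $D_2\ge c$, so that the support of $D_2$ is $Z$. Let $R=H^0(\cO_c)$, and trivialize $\cO(1)$ near $Z$. Then $e(f)=\epsilon(f|_c)$ for a linear form $\epsilon$ on $R$. The map $f_2\mapsto y=f_2|_c$ is an affine surjection from the chart of $P_b$ onto $R$, and it sends $D_2$ to $0$. Write this chart as the product of $R$ and an affine space. Near $D_2$, the sheaf $\one_b$ is the constant sheaf on the set where $y(s)\ne0$ for all $s\in S\cap Z$, extended by zero. Since $g|_c$ is a unit of $R$, the substitution
\[
(y,g)\longmapsto(y\cdot g|_c,\ g)
\]
is an automorphism of $R\times U'^{(r)}$. It fixes $\{0\}\times U'^{(r)}$ pointwise, preserves the conditions $y(s)\ne0$, and removes $g$ from the phase. Thus (\ref{model}) becomes the external product of $\cF^{(r)}$ with a sheaf on a variety of dimension $m-r+1$. By the K\"unneth formula, its direct image along the stratum is the tensor product of $\cF^{(r)}$ with a single stalk of the direct image of that sheaf. This stalk lies in degrees at most $m-r+1$ by Artin's theorem. The claim follows.

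\smallskip
\emph{Step 3.} Since $U'$ is affine and $\cF$ is geometrically irreducible, $H^*_c(U',\cF)$ lies in degree $1$. By the K\"unneth formula, $H_c^*(U'^{(r)},\cF^{(r)})$ lies in degree $r$. Step 2 now shows that the compactly supported cohomology of $\cC$ on each stratum lies in degrees at most $m+1$. This proves (\ref{goal}).
\end{proof}

\begin{lemma}\label{euler}
Let $m\ge n$ and $e\ne0$. The Euler characteristic of the stalk of $\cP_m$ at $e$ has absolute value at most $2^{n-2}$. It equals $2^{n-3}$ for generic $e$.
\end{lemma}

\begin{proof}
Let $H_e\subset P_m$ be the hyperplane defined by $e$. Integration along the fibres of $V_m\setminus\{0\}\to P_m$ gives
\[
\chi_c(V_m,\cG\otimes\cL_\psi(e))=\chi(H_e,\cF^{(m)})-\chi(P_m,\cF^{(m)}).
\]
By a theorem of Deligne \cite{Il}, two constructible sheaves on a projective variety have the same Euler characteristic if their classes in the Grothendieck group agree \'etale locally. This also follows from the index formula in \cite{Sai}, and it applies to $\ell$-adic sheaves by reduction modulo $\ell$. By Lemma \ref{local}, we may therefore replace $\cF^{(m)}$ by $\cE^{(m)}$.

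Put $W_b=\{f\in V_b:e(fV_{m-b})=0\}$. In (\ref{E}), the fibre of $\sigma_{a,b}^{-1}(H_e)$ over $D_2\in U^{(b)}$ is all of $P_a$ if $D_2\in\PP(W_b)$, and is a hyperplane otherwise. The sum $\sum_{b\le m}\chi_c(U^{(b)})$ is the coefficient of $u^m$ in $(1-u)^{n-3}$, which is zero. We obtain
\begin{equation}\label{chi}
\chi_c(V_m,\cG\otimes\cL_\psi(e))=\sum_{b=0}^m\chi_c\big(\PP(W_b)\cap U^{(b)}\big).
\end{equation}
The variety $\PP(W_b)\cap U^{(b)}$ is the complement of the $n$ hyperplanes $f(s)=0$. Suppose that it is non-empty, and let $r_b$ be the rank of the evaluation map $W_b\to\bar\F_q^{\,S}$. By deletion and restriction, its Euler characteristic has absolute value at most $\binom{n-2}{r_b-1}$. It equals $(-1)^{r_b-1}\binom{n-2}{r_b-1}$ if the hyperplanes are in general position.

Choose a coordinate $t$ on $C$ which is finite on $S$. Then $W_{b+1}\supset W_b+tW_b$. A subspace of $\bar\F_q^{\,S}$ which is stable under $t$, and on which no coordinate vanishes identically, is the whole space. Hence the ranks $r_b$ of the non-empty terms increase strictly until they reach $n$, where the binomial coefficient is zero. So (\ref{chi}) has absolute value at most $2^{n-2}$.

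A generic Hankel matrix has maximal rank. For generic $e$ and $S'\subset S$, the sections in $W_b$ which vanish on $S'$ therefore form a space of dimension $\max(0,2b-m-|S'|)$. Thus the hyperplanes are in general position, and (\ref{chi}) equals
\[
(-1)^{m+1}\sum_{w\equiv m\ ({\rm mod}\ 2)}\binom{n-2}{w-1}=(-1)^{m+1}2^{n-3}.
\]
The shift $[m+1]$ in the definition of $\cP_m$ removes the sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stalk}]
The sheaf $\cF^{(m)}$ is pure. Up to shift, it is the middle extension of a geometrically irreducible lisse sheaf on the space of reduced divisors in $U$. Its cohomology on $P_m$ is $\bigwedge^mH^1(C,\cF)[-m]$, which is zero because $m>n-4$. Hence extension by zero across the origin of $V_m$ agrees with the direct image, and $\cG[m+1]$ is pure, perverse and geometrically irreducible. The Fourier transform preserves these properties \cite{Lau}. The same vanishing shows that the stalk of $\cP_m$ at $0$ is zero.

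By perversity and Lemma \ref{vanish}, the stalks lie in degrees $0$ and $1$. By Lemma \ref{euler}, the generic rank is $2^{n-3}$. So $\cP_m$ has full support and is a middle extension up to shift. In particular, $\dim H^0$ is everywhere at most the generic rank. Finally, Lemma \ref{euler} gives $\dim H^1\le\dim H^0+2^{n-2}$.
\end{proof}

\section{An eigensheaf for the division algebra}

Let $k_0$ be twice the least common multiple of the degrees of the places of $N$. We call $k\ge1$ \emph{split} if $k_0\mid k$, and \emph{non-split} if $k\equiv1\pmod{k_0}$. The algebra $B\otimes\F_{q^k}$ is a matrix algebra in the first case. In the second case, it is a division algebra with the same ramified places as $B$.

Let $X_k$ be the set (\ref{X}) for $B\otimes\F_{q^k}$. Its points are the isomorphism classes of locally free right $\cR\otimes\F_{q^k}$-modules of rank one whose reduced norm has degree $0$ or $1$. The measure of a point $x$ is proportional to $1/|\Aut x|$. Let $\cM$ be the stack over $\F_q$ of such modules of degree $0$. Thus $\cM(\F_{q^k})$ is one half of $X_k$. By Morita equivalence, $\cM\otimes\F_{q^{k_0}}$ is the stack of rank $2$ vector bundles $E$ of some fixed degree $\delta$, with a line in $E_s$ for each $s\in S$. In particular, $\cM$ is smooth and geometrically irreducible of dimension $n-4$.

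For split or non-split $k$, the sheaf $\cF$ over $\F_{q^k}$ corresponds to a newform $\varphi_k$ on $X_k$, unique up to a scalar. For an effective divisor $D$ on $U$, the Hecke operator $T_D$ sums a function over all submodules of relative norm $D$, and
\[
T_D\varphi_k=q^{k\deg D/2}\lambda_k(D)\varphi_k .
\]
For non-split $k$, we take $\varphi_k$ to be real, and we may assume that $\varphi_1=\varphi$. Since $\cF$ is geometrically irreducible, $\varphi_k$ is orthogonal to $(-1)^{\deg}\varphi_k$. So it has the same norm on the two halves of $X_k$.

We use perverse sheaves and weights on stacks \cite{LO,Su}, and we allow Weil sheaves. Two standard facts will be needed.
\begin{itemize}
\item[(T1)] Suppose that two pure complexes of the same weight have the same trace functions over all large extensions. If one of them is a shifted irreducible perverse sheaf, then they are isomorphic. Indeed, their classes in the Grothendieck group agree \cite[1.1.2]{Lau}, and perverse cohomology sheaves in different degrees have different weights \cite[5.4.4]{BBD}.
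\item[(T2)] Let $Y$ be a smooth geometrically connected variety. Let $t_{i,k}$ be the trace functions of geometrically irreducible lisse sheaves on $Y$, pure of weight $0$ and pairwise geometrically non-isomorphic. Then $q^{-k\dim Y}\sum_{Y(\F_{q^k})}t_{i,k}\overline{t_{j,k}}$ tends to $\delta_{ij}$ as $k\to\infty$, by \cite{De}.
\end{itemize}

For $i=1,2$, let $\cM_i\subset\cM$ be the reduced locally closed substack on which $\dim\End(x)=i$. It is of finite type, since a bound on $\dim\End(x)$ bounds the splitting type of $E$. The substack $\cM_1$ is open and dense. The automorphism groups are connected and form a flat family over $\cM_i$, so $\cM_i$ is a gerbe over an algebraic space $Y_i$. Every sheaf on $\cM_i$ descends to $Y_i$. By Lang's theorem, $Y_i(\F_{q^k})$ is the set of isomorphism classes in $\cM_i(\F_{q^k})$.

If $k$ is non-split and $x\in\cM(\F_{q^k})$, then $\End(x)$ is a finite subring of a quaternion division algebra over $\F_{q^k}(T)$. It is therefore $\F_{q^k}$ or $\F_{q^{2k}}$. This shows that
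\begin{equation}\label{points}
\cM(\F_{q^k})/\!\cong\ =\ Y_1(\F_{q^k})\sqcup Y_2(\F_{q^k}),\qquad|\Aut x|=q^{ik}-1\ \text{ on }Y_i .
\end{equation}

\begin{proposition}\label{eigen}
There is a complex $\cA$ on $\cM$ over $\F_q$, pure of weight $0$, whose trace functions $a_k$ have the following properties.
\begin{itemize}
\item[(a)] The complex $\cA[n-4]$ is a geometrically irreducible perverse sheaf with full support, and $|a_k(x)|\le2^{n-1}q^{k/2}$ for all $k$ and $x$.
\item[(b)] As $k\to\infty$ through non-split values, $\sum_{x\in\cM(\F_{q^k})}|a_k(x)|^2/|\Aut x|\sim q^{k(n-4)}$.
\item[(c)] For all large non-split $k$, the function $a_k$ is a non-zero multiple of the restriction of $\varphi_k$ to $\cM(\F_{q^k})$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the construction over $\F_{q^{k_0}}$.} This is Drinfeld's construction \cite{Dr1,Dr2}; see also \cite{He}. We recall it because we need the stalks.

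Let $m\ge n$ with $m\equiv\delta\pmod2$. Put $L=\cO(\frac{\delta-m-2}2)$ and $L'=\cO(\frac{\delta+m+2}2)$. An element $e\in V_m^\vee={\rm Ext}^1(L',L)$ defines a bundle $E_e$ with the lines $L_s\subset(E_e)_s$. This gives a map $p_m:V_m^\vee\to\cM$. The cokernel of its differential is $H^1(C,\cO(m+2-n))=0$, so $p_m$ is smooth. Each fibre is a $\mathbb G_m$-torsor over an open subset of a vector space of maps $L\to E$. The non-empty fibres are thus geometrically irreducible. By weak approximation, every point of $\cM(\F_{q^k})$ with $k$ split lifts to $V_m^\vee(\F_{q^k})$ for some $m\ge n$.

For split $k$, the Whittaker expansion \cite[Lemma 1.4]{Sa1} states that
\[
\varphi_k(E_e)=c_k\,q^{-km/2}\sum_{0\ne f\in V_m(\F_{q^k})}\lambda_k(\dv f)\psi_k(e(f)),
\]
with $c_k\ne0$ independent of $m$ and $e$. We normalize $\varphi_k$ so that $\varphi_k\circ p_m$ is the function (\ref{twist}) for all such $m$.

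Fix one $m$. The two pullbacks of $\cP_m$ to $V_m^\vee\times_{\cM}V_m^\vee$ have the same trace functions. They are shifted irreducible perverse sheaves \cite[4.2.6]{BBD}, so they are isomorphic by (T1). Normalize the isomorphism to be the identity on the diagonal. It then satisfies the cocycle condition, because the pullback to the triple fibre product has only scalar endomorphisms. Thus $\cP_m$ descends to the image of $p_m$. Let $\cA$ be its middle extension to $\cM$, with the same shift.

For any other $m'$, the complexes $p_{m'}^*\cA$ and $\cP_{m'}$ are middle extensions. Their traces agree on a dense open set over all large extensions, so they are isomorphic. It follows that $\cA$ has trace function $\varphi_k$ for every split $k$. It also follows that all stalks of $\cA$ obey the bounds of Theorem \ref{stalk}.

\smallskip
\emph{Step 2: descent to $\F_q$.} Let $\sigma$ be the Frobenius automorphism of the constant field. Since $\cF$ is defined over $\F_q$, the newforms $\varphi_k\circ\sigma$ and $\varphi_k$ have the same Hecke eigenvalues for split $k$. So they are proportional. By (T2), applied on a dense open subvariety of $Y_1$, the complexes $\sigma^*\cA$ and $\cA$ are geometrically isomorphic. An isomorphism gives $\cA$ a Weil structure over $\F_q$. Its $k_0$-th power is a scalar multiple of the original structure, and we rescale it so that the scalar is $1$.

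Now $\cA$ is pure of weight $0$ over $\F_q$. Its stalks in degree $i$ have weight at most $i$, so
\[
|a_k(x)|\le2^{n-3}+3\cdot2^{n-3}q^{k/2}\le2^{n-1}q^{k/2}.
\]
This proves (a). For (b), we use (\ref{points}). A substack of codimension $c$ in $\cM_1\cup\cM_2$ has mass $O(q^{k(n-4-c)})$. Since $\cA$ is a middle extension, its $H^1$ is supported in codimension at least $2$. Therefore the complement of a dense open subset of $\cM_1$ contributes $O(q^{k(n-5)})$, and (b) follows from (T2).

\smallskip
\emph{Step 3: the Hecke property.} Consider the stack of chains $I\supset I'\subset I''$ with $I,I''\in\cM$, where $I/I'$ and $I''/I'$ are simple modules supported at points $v,v'\in U$. The maps to $(I,v,v')$ and to $(I'',v,v')$ are smooth and proper. Pull $\cA$ back through $I''$ and push it forward to $\cM\times U\times U$. The result is pure of weight $0$, with trace function $T_vT_{v'}a_k$. For split $k$, this is also the trace function of
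\[
(\cA\boxtimes\cF\boxtimes\cF)[-2](-1).
\]
By (T1), the two complexes are isomorphic over $\F_{q^{k_0}}$. Both are defined over $\F_q$ and are geometrically irreducible up to shift. So their Frobenius structures differ by a scalar $\alpha$ with $\alpha^{k_0}=1$. For non-split $k$, we get
\begin{equation}\label{hecke}
T_vT_{v'}a_k=\alpha\,q^k\lambda_k(v)\lambda_k(v')\,a_k,\qquad v,v'\in U(\F_{q^k}).
\end{equation}
For large $k$, we have $a_k\ne0$ by (b), and $\sum_v\lambda_k(v)^2\sim q^k$ by (T2). Since $T_v^2$ is positive semi-definite, $\alpha=1$.

Let $k$ be large and non-split. Extend $a_k$ by zero to $X_k$, and let $\pi'$ be an automorphic representation in which it has a non-zero component. By (\ref{hecke}), the normalized eigenvalues of $\pi'$ satisfy $\lambda'(v)=\pm\lambda_k(v)$ for all $v\in U(\F_{q^k})$, with a sign independent of $v$. This excludes the one-dimensional representations, for which $|\lambda'(v)|>2$. Thus $\pi'$ corresponds to a lisse sheaf $\cF'$ on $U\otimes\F_{q^k}$ of rank $2$, tame, pure of weight $0$, with trivial determinant. If $\cF'$ were not geometrically isomorphic to $\cF$, Deligne's theorem \cite{De} would give
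\[
\sum_v\lambda_k(v)^2=\Big|\sum_v\lambda_k(v)\lambda'(v)\Big|\le4(n-2)q^{k/2},
\]
which is false for large $k$. Hence $\cF'$ is $\cF$ or its twist by $(-1)^{\deg}$. By multiplicity one, $a_k$ is a linear combination of $\varphi_k$ and $(-1)^{\deg}\varphi_k$. This proves (c).
\end{proof}

\section{Proof of Theorem \ref{thm}}

Part (c) of Proposition \ref{eigen} concerns large $k$, and we need $k=1$. In this section, $k$ is always non-split. An \emph{exponential polynomial} will mean a sequence $k\mapsto\sum_\beta c_\beta\beta^k$, where the sum is finite, $c_\beta\in\C$ and $|\beta|\in q^{\mathbb Z/2}$. If two such sequences agree for all large $k\equiv1\pmod{k_1}$, then they agree at $k=1$.

For functions on $\cM(\F_{q^k})$, put $\langle f,g\rangle=\sum_xf(x)g(x)/|\Aut x|$, without complex conjugation. Define
\[
\nu_k=(1-q^{-2k})\langle a_k,a_k\rangle .
\]
By (\ref{points}) and the trace formula on $Y_1$ and $Y_2$, the sequence $\nu_k$ is an exponential polynomial. For large $k$, the function $a_k$ is a multiple of a real function, so Proposition \ref{eigen}(b) gives
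\begin{equation}\label{nuasy}
|\nu_k|\sim q^{k(n-4)}.
\end{equation}

We first write the projection onto $\varphi_k$ as an algebraic exponential sum. Let $z_k(j)=|U^{(j)}(\F_{q^k})|$. For $x,y\in\cM(\F_{q^k})$, put
\begin{equation}\label{kernel}
K_k(x,y)=\sum_{r=0}^{2n}z_k(2n-r)\,q^{-kr}\sum_{h}\lambda_k(\dv\Nrd h),
\end{equation}
where $h$ runs over the homomorphisms $y\otimes\cO(-r)\to x$ whose reduced norm is non-zero at every point of $S$. By the trace formula, $K_k$ is the trace function of an integer combination of mixed complexes of integer weights on $\cM\times\cM$, independent of $k$.

Let $\gamma_1,\dots,\gamma_{4n-7}$ be the Frobenius eigenvalues on $H^1_c(U\otimes\bar\F_q,\cF\otimes\cF)$, and put
\begin{equation}\label{rho}
\rho_k=q^{4nk}\prod_{i=1}^{4n-7}\big(1-(\gamma_i/q)^k\big).
\end{equation}
At each point of $S$, the inertia invariants of $\cF\otimes\cF$ have weights $0$ and $-2$. The global invariants have dimension $1$ and weight $0$. The localization sequence and Deligne's theorem therefore show that
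\begin{equation}\label{weights}
\text{$2n-6$ of the $\gamma_i$ have weight $1$,\quad $n-1$ have weight $0$,\quad $n$ have weight $-2$.}
\end{equation}
In particular, $\rho_k\ne0$.

\begin{lemma}\label{proj}
For every non-split $k$, including $k=1$, we have
\[
K_k(x,y)=\rho_k\,\frac{\varphi_k(x)\varphi_k(y)}{\langle\varphi_k,\varphi_k\rangle}.
\]
\end{lemma}

\begin{proof}
The function $K_k$ is the kernel, for the pairing $\langle\ ,\ \rangle$, of the operator
\[
\sum_{r=0}^{2n}z_k(2n-r)\,q^{-kr}\sum_{D\in U^{(2r)}(\F_{q^k})}\lambda_k(D)T_D .
\]
Let $\pi'$ occur in the functions on $X_k$, with normalized eigenvalues $\lambda'(D)$ and rank $2$ sheaf $\cF'$. If $\pi'$ is one-dimensional, then $\cF'$ is geometrically constant. In all cases $\cF'$ is tame with trivial determinant. The Rankin--Selberg identity over $\F_{q^k}$ reads
\[
Z(U,u^2)\sum_D\lambda_k(D)\lambda'(D)u^{\deg D}=L(U,\cF\otimes\cF',u).
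\]
So the operator acts on $\pi'$ by the coefficient of $u^{4n}$ in this $L$-function.

If $\cF'$ is not geometrically isomorphic to $\cF$, the $L$-function is a polynomial of degree $4n-8$, and the coefficient is zero. If $\cF'=\cF$, the $L$-function is $\prod_i(1-\gamma_i^ku)/(1-q^ku)$, and the coefficient is $\rho_k$. Twisting by $(-1)^{\deg}$ replaces $u$ by $-u$ and gives the same coefficient. Hence the operator is $\rho_k$ times the orthogonal projection onto the span of $\varphi_k$ and $(-1)^{\deg}\varphi_k$. Restriction to $\cM(\F_{q^k})$ gives the lemma.
\end{proof}

Together with Proposition \ref{eigen}(c), the lemma gives, for all large non-split $k$,
\begin{equation}\label{key}
\nu_k\,K_k(x,y)=(1-q^{-2k})\rho_k\;a_k(x)a_k(y).
\end{equation}

\begin{lemma}\label{divide}
There are a multiple $k_1$ of $k_0$ and an exponential polynomial $\mu_k$ such that
\[
\nu_k\mu_k=(1-q^{-2k})\rho_k\qquad\text{for all large }k\equiv1\pmod{k_1}.
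\]
\end{lemma}

\begin{proof}
Choose a smooth dense open subvariety $Y$ of $Y_1\times Y_1$ on which $\cA\boxtimes\cA$ and the cohomology sheaves defining $K_k$ are lisse. On $Y$, the function $K_k$ is an integer combination of trace functions of irreducible lisse sheaves, each pure of integer weight.

An irreducible sheaf which is geometrically reducible is induced from $\F_{q^d}$ for some $d>1$, and its trace is zero when $d\nmid k$. Choose $k_1$ divisible by $k_0$ and by all these $d$. Group the remaining sheaves by geometric isomorphism class. For $k\equiv1\pmod{k_1}$, we obtain
\[
K_k=\sum_{i\ge0}\mu_{i,k}\,t_{i,k}\qquad\text{on }Y(\F_{q^k}),
\]
where the $\mu_{i,k}$ are exponential polynomials, the $t_{i,k}$ are as in (T2), and $t_{0,k}(x,y)=a_k(x)a_k(y)$. For large $k$, the functions $t_{i,k}$ are linearly independent by (T2). Comparison with (\ref{key}) shows that $\mu_k=\mu_{0,k}$ has the required property.
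\end{proof}

Put $\eta=1-q^{-1/2}$.

\begin{lemma}\label{lower}
We have $|\nu_1|\ge q^{n-4}\eta^{5n-5}$.
\end{lemma}

\begin{proof}
By (\ref{rho}) and (\ref{weights}), we can write
\[
(1-q^{-2k})\rho_k=q^{4nk}\prod_i(1-\omega_i^k),\qquad|\omega_i|=q^{-w_i/2},
\]
where $w_i$ is $1$ for $2n-6$ indices, $2$ for $n-1$ indices, and $4$ for $n+1$ indices. Thus
\begin{equation}\label{count}
\sum_i\lceil w_i/2\rceil=5n-5 .
\end{equation}

Let $\Gamma\subset\C^*$ be generated by $q$, the $\omega_i$, and the bases $\beta$ which occur in $\nu_k$ and $\mu_k$. Replace $k_1$ by a multiple, so that $\Lambda=\Gamma^{k_1}$ is free abelian. Write $k=1+k_1j$. The map sending $[\tau]$ to the sequence $(\tau^j)_{j\ge0}$ embeds the group ring $\C[\Lambda]$ in the ring of sequences, and no non-zero element maps to a sequence which is eventually zero. The ring $\C[\Lambda]$ is a Laurent polynomial ring, so it has unique factorization. By Lemma \ref{divide}, the element $\nu$ divides $\prod_i(1-\omega_i[\omega_i^{k_1}])$ in this ring.

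Write $\omega_i^{k_1}=\tau_i^{d_i}$, with $d_i\ge1$ and $\tau_i$ primitive in $\Lambda$. Since $|\tau_i|\in q^{k_1\mathbb Z/2}$, the integer $d_i$ divides $w_i$. The factorization into irreducible elements is
\[
1-\omega_i[\omega_i^{k_1}]=\prod_{\xi^{d_i}=\omega_i}\big(1-\xi[\tau_i]\big),\qquad|\xi|=q^{-w_i/(2d_i)}\le q^{-1/2}.
\]
It follows that
\[
\nu_{1+k_1j}=c\,\tau^j\prod_{(i,\xi)\in J}(1-\xi\tau_i^{\,j})\qquad\text{for all }j\ge0,
\]
for some $c\in\C^*$, some $\tau\in\Lambda$, and some subset $J$ of the pairs $(i,\xi)$. As $j\to\infty$, the product tends to $1$. By (\ref{nuasy}), this forces $|c|=q^{n-4}$.

Now take $j=0$. If $d_i=1$, the factors with index $i$ contribute at least $\eta$. Otherwise $d_i$ is $2$ or $4$, and the roots $\xi$ fall into $d_i/2\le w_i/2$ pairs $\pm\xi$. Each pair contributes $1$, $|1\pm\xi|$ or $|1-\xi^2|$, and each of these is at least $\eta$. The lemma follows from (\ref{count}).
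\end{proof}

We can now finish the proof. Right translation replaces $\cR$ by a locally conjugate order and preserves both norms. So it is enough to bound $\varphi$ at a point $x\in\cM(\F_q)$. For $y=x$, both sides of (\ref{key}) are exponential polynomials in $k$. Hence (\ref{key}) also holds for $k=1$. Since $\rho_1$ and $\nu_1$ are non-zero, Lemma \ref{proj} with $k=1$ gives
\begin{equation}\label{final}
\frac{\varphi(x)^2}{\langle\varphi,\varphi\rangle}=\frac{(1-q^{-2})\,a_1(x)^2}{\nu_1}.
\end{equation}
Eichler's mass formula, that is, the Tamagawa number formula for $B^*$ \cite{We}, states that
\[
\langle1,1\rangle=\frac{\prod_{v\mid N}(q^{\deg v}\mp1)}{(q-1)^2(q^2-1)},
\]
with the minus sign at the ramified places of $B$. The numbers $(1+q^{-1})^{-1}$, $1-q^{-1}$ and $1-q^{-2}$ are all at least $\eta$. Therefore $\langle1,1\rangle\le q^{n-4}\eta^{-n-3}$. The two halves of $X$ have the same measure, and $\varphi$ has the same norm on both, so $\|\varphi\|_2^2=\langle\varphi,\varphi\rangle/\langle1,1\rangle$. By (\ref{final}), Proposition \ref{eigen}(a) and Lemma \ref{lower}, we conclude that
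\[
\frac{|\varphi(x)|^2}{\|\varphi\|_2^2}\le\frac{q^{n-4}\eta^{-n-3}\cdot4^{n-1}q}{q^{n-4}\eta^{5n-5}}\le q\,\big(2\eta^{-3}\big)^{2n}.
\]
This proves Theorem \ref{thm}. \qed

\begin{proof}[Proof of Corollary \ref{cor2}]
Here $N=\mathfrak p+\infty$ and $n=d+1$. The ideal classes are the orbits of $B_\infty^*$ on $X$, and each orbit has one point in each half of $X$. Since $\mathfrak p$ splits in $\F_{q^2}(T)$, this field does not embed in $B$. So all automorphism groups equal $\F_q^*$, and the measure on the ideal classes is uniform. The order is maximal, so the constant function and the newforms invariant under $B_\infty^*$ form an orthogonal basis of eigenvectors. By Theorem \ref{thm}, the corresponding unit vectors have entries at most $\sqrt q\,C_q^{d+1}h^{-1/2}$. Finally, $h\ge q^{d-2}$ gives $C_q^{d+1}\le C_q^3h^{\theta_q}$.
\end{proof}

\section{Further questions}

The factor $2^{\deg N}$ in Theorem \ref{thm} comes from the generic rank of $\cA$. It cannot be removed by bounding each Frobenius eigenvalue separately.

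\begin{problem}
Prove (\ref{sup}) with $\theta=0$ for a fixed $q$.
\end{problem}

Most of the factor $\eta^{-3\deg N}$ comes from Lemma \ref{lower}, where we know only that $\nu_k$ is a partial product of an explicit expression. For the matrix algebra, the Rankin--Selberg method computes the norm of a Whittaker normalized newform exactly.

\begin{problem}
For non-split $k$, determine $\langle a_k,a_k\rangle$ exactly in terms of the adjoint $L$-function of $\cF$.
\end{problem}

\begin{remark}
The hypothesis that $N$ is squarefree is used in Lemma \ref{local}, through the unipotence of the local monodromy. At a supercuspidal place, $\cF$ need not have a local filtration with quotients of rank one, and a different local model would be needed. It would also be interesting to replace $\PP^1$ by a fixed curve of higher genus, or $B$ by a division algebra of higher degree.
\end{remark}

\end{document}
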